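\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\e}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\info}{\mathbf{i}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Intervals in sumsets]{Local entropy, intervals in sumsets, and a Kakeya problem for Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
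Let $Y\subseteq\RR$ be a self-similar set with more than one point. We prove that if $X$ is an arbitrary closed $\times m$-invariant set and $\dim X+\dim Y>1$, then $X+tY$ contains an interval for almost every $t$. The same conclusion holds for every Borel set $X$ whose dimension is close enough to $1$. As a consequence, a set which contains a translate of $tY$ for a positive measure set of ratios $t$ cannot be Lebesgue null. Thus the Besicovitch--Rado--Kinney construction for circles has no counterpart for the middle-third Cantor set. We also bound the associated maximal operator with no loss in the scale. The proofs rest on a local entropy estimate for families of lines which requires no stationarity of the family.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and history}

We write $\dim$ for Hausdorff dimension. Given Borel sets $X,Y\subseteq\RR$, the sumsets $X+tY$ are rescaled projections of $X\times Y$. By Marstrand's theorem \cite{Marstrand}, if $\dim X+\dim Y>1$ then almost all of them have positive Lebesgue measure. One would like to improve this in two ways when the sets have a dynamical origin: by identifying the exceptional $t$, and by replacing positive measure with non-empty interior.

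At the level of dimension the first problem is well understood. Call a closed set $X\subseteq[0,1]$ \emph{$\times m$-invariant} if it is mapped into itself by $x\mapsto mx\bmod 1$. Following work of Peres and Shmerkin \cite{PS}, Hochman and Shmerkin \cite{HS} proved Furstenberg's conjecture that
\[
\dim(X+tY)=\min\{1,\dim X+\dim Y\}\qquad\text{for all }t\neq0
\]
when $X$ is $\times m$-invariant, $Y$ is $\times n$-invariant and $\log m/\log n$ is irrational. Shmerkin \cite{Sh19} and Wu \cite{Wu19} later proved the companion conjecture on intersections. Hochman asked whether the sum has positive measure when the dimensions add up to more than $1$; see \cite[Section 5.1]{GMR}. For recent progress on positive measure and absolute continuity in the self-similar and self-conformal settings see \cite{JS,ARW}.

Much less is known about the second problem. No assumption on the dimensions of $X$ and $Y$ can produce an interval (Section \ref{sub:limits}). Moreira and Yoccoz \cite{MY} proved Palis's conjecture that generic pairs of non-linear dynamically defined Cantor sets, of total dimension greater than $1$, have an interval in their sum. Takahashi \cite{Ta} adapted their method to perturbations of self-similar sets. These arguments renormalize and perturb iterated function systems, and so need both summands to be attractors. A general invariant set has no such structure. It may, for example, be minimal and still have positive dimension.

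\subsection{Sets containing many copies of a Cantor set}

The problem is already interesting when $X$ has full Lebesgue measure, because it is then a problem of Kakeya type: $z\notin X-tY$ means that the null set $\RR\setminus X$ contains $z+tY$. Can a null set contain a homothetic copy of $Y$ of every size?

For circles in the plane the answer is yes, by constructions of Besicovitch and Rado \cite{BR} and of Kinney \cite{Ki}. Wolff \cite{Wo} showed that such sets have full dimension, by bounding a maximal operator up to an unavoidable loss in the scale. For Cantor sets on the line, most attention has gone to the version in which centers rather than sizes are prescribed. There {\L}aba and Pramanik \cite{LP} obtained positive measure for certain specially constructed Cantor sets, M\'ath\'e found other Cantor sets for which it fails, and Hochman \cite{Ho16} proved a gain in dimension for all porous sets. Keleti \cite{Ke} surveys this work. The middle-third Cantor set is a difficult case for Fourier methods, since it carries no probability measure whose Fourier transform decays.

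\subsection{Results}

A self-similar set is the attractor of a finite family of contracting similarities of $\RR$. No separation is assumed, but we always exclude singletons. Our first result gives intervals at the sharp dimension threshold, with one of the summands an arbitrary invariant set.

\begin{thm}\label{thm:invariant}
Let $X$ be a $\times m$-invariant set or a self-similar set, and let $Y$ be a self-similar set. If $\dim X+\dim Y>1$, then $X+tY$ contains an interval for Lebesgue almost every $t$.
\end{thm}

In particular $Y$ may be any $\times n$-invariant set of finite type, since such a set contains self-similar sets of almost the same dimension. No arithmetic relation between $m$ and $n$ is excluded.

When the first summand has large dimension, it needs no structure at all.

\begin{thm}\label{thm:borel}
For every self-similar set $Y$ there is an $\e>0$ such that, for every Borel set $A\subseteq\RR$ with $\dim A>1-\e$,
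\[
\dim\{t\,:\,A+tY\text{ has empty interior}\}\le1-\e.
\]
\end{thm}

This answers the question of the previous subsection for all self-similar sets.

\begin{cor}\label{cor:kakeya}
For every self-similar set $Y$ there is an $\e>0$ such that, for every Lebesgue null set $E\subseteq\RR$,
\[
\dim\{t\,:\,E\text{ contains a translate of }tY\}\le1-\e.
\]
\end{cor}

There is also a quantitative form. By a \emph{Cantor measure} with ratio $r\in(0,1)$ we mean the law $\mu$ of $\sum_{i\ge0}d_ir^i$, where the $d_i$ are independent and uniform on a finite set $\Lambda\subseteq\RR$ with $|\Lambda|\ge2$, and the sets $d+r\supp\mu$, $d\in\Lambda$, are disjoint. Its dimension is $\log|\Lambda|/\log(1/r)\in(0,1)$.

\begin{thm}\label{thm:maximal}
For every Cantor measure $\mu$ there is a $p_0<\infty$ such that, for $p>p_0$ and all Borel functions $f$ on $\RR$,
\[
\int_{1/2}^1\ \sup_{z\in\RR}\int|f(z+ty)|\,d\mu(y)\,dt\le C_{\mu,p}\|f\|_p .
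\]
\end{thm}

We do not obtain Theorem \ref{thm:invariant} when both summands are arbitrary invariant sets, nor do we determine the best $\e$ in Theorem \ref{thm:borel}. See Section \ref{sub:limits}.

\subsection{Local entropy and uniform estimates}

All of these results come from one estimate. Call a non-empty compact set $X\subseteq\RR$ \emph{self-covering}, with ratio $\rho\in(0,1)$, if there is a $C$ such that for every integer $b\ge0$ and every interval $I$ of length $\rho^b$, the set $X\cap I$ is covered by $C$ translates of $\rho^bX$. Examples are $[0,1]$, all $\times m$-invariant sets, and the supports of Cantor measures.

Fix a smooth probability density $\varphi$ supported in $[-1,1]$. Let $\varphi_n(x)=2^n\varphi(2^nx)$ and $\psi_n=\varphi_{n+1}-\varphi_n$, and let $\mu_t$ be the image of $\mu$ under $y\mapsto ty$.

\begin{thm}\label{thm:main}
Let $X$ be a self-covering set of upper box dimension $\alpha$, and let $\mu$ be a Cantor measure of dimension $\beta>1-\alpha$. There are compact sets $T\subseteq(0,1]$, of measure arbitrarily close to $1$, with the following property. For some $\e>0$ and $n_0$, if $n\ge n_0$ and $\nu$ is a measure on $X$ with
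\begin{equation}\label{eq:frostman}
\nu(I)\le|I|^{\alpha-\e}\quad\text{for all intervals }I\text{ with }|I|\le1,
\end{equation}
then
\[
\bigl|\{t\in T\,:\,\|\nu*\mu_t*\psi_n\|_\infty>2^{-\e n}\}\bigr|\le2^{-\e n}.
\]
If $X=[0,1]$, one may take $T=[1/2,1]$.
\end{thm}

In particular $\nu*\mu_t$ has a H\"older continuous density for almost every $t\in T$.

Let us describe the argument informally. If the theorem fails, then for many slopes $t$ there is a line $x+ty=z(t)$ along which the convolution oscillates at scale $2^{-n}$. An $L^2$ estimate shows that oscillation is rare, but it cannot exclude one bad line in each direction. We write $\mu=\mu'*\mu''$, where $\mu''$ uses a sparse set of digits, and absorb $\mu''$ into the lines. There are now so many lines that a point of $X\times\supp\mu'$ does not determine the slope of a line passing near it.

Take two such points near the same line, at distance $2^{-\tau}$ from each other. Changing an undetermined digit of the slope, in position $j$, moves the line relative to one point by $2^{-j-\tau}$ more than relative to the other. On the other hand, the chain rule shows that most digits of the slope say almost nothing about the position of the line relative to either point. These facts are compatible only if the law of that position is almost translation invariant. Averaging over scales, the position has full entropy, and so it cannot stay in the small set where oscillation occurs.

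Several ingredients are borrowed. Passing from bounded windows of scales to a global conclusion is the method of local entropy averages of \cite{HS}. That a lack of entropy growth forces almost invariance is the principle behind Hochman's inverse theorem \cite{Ho14}. The use of many lines through nearly the same point goes back to Furstenberg \cite{Fu70} and Wu \cite{Wu19}, and related comparisons between nearby projections appear in \cite{Or,Wu25}. The splitting of $\mu$ is from \cite{Sh14}, and the subadditive cocycle in Section \ref{sec:slices} is modeled on the one in \cite{NPS}. The only deep result we quote is Shmerkin's inverse theorem for $L^q$ norms.

\subsection{Outline of the paper}

Section \ref{sec:notation} fixes notation, and Section \ref{sec:invariance} relates mutual information to almost invariance. Section \ref{sec:incidence} contains the entropy estimate for families of lines. In Section \ref{sec:slices} we apply it to slices and to slopes. Section \ref{sec:fourier} bounds the set of large Fourier coefficients of a measure. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and the remaining results in Section \ref{sec:applications}.

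\section{General notation and conventions}\label{sec:notation}

Logarithms are to base $2$, and $|\cdot|$ denotes Lebesgue measure or cardinality. For $u\in\RR$ we put $[u]_j=\lfloor2^ju\rfloor$; this labels the dyadic interval of length $2^{-j}$ containing $u$.

Shannon entropy and mutual information are denoted by $H$ and $I$. For a discrete random variable $V$, its \emph{information} $\info(V)$ is the random variable equal to $-\log\PP(V=v)$ on the event $\{V=v\}$. Conditional information is defined in the same way. If $V'$ takes at most $2^s$ values on each level set of $V$, then, since $\info(V')\le\info(V)+\info(V'\mid V)$,
\begin{equation}\label{eq:info}
\PP\bigl(\info(V')>\info(V)+s+u\bigr)\le2^{-u}\qquad(u>0).
\end{equation}
We work with sequences indexed by $N\to\infty$, possibly along a subsequence. \emph{With high probability} means with probability $1-o(1)$.

If $X$ is self-covering of upper box dimension $\alpha$, then for every $\eta>0$, every interval $I$ and every $k\ge0$,
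\begin{equation}\label{eq:cover}
X\cap I\text{ is covered by }O_\eta(2^{(\alpha+\eta)k})\text{ intervals of length }2^{-k}|I|.
\end{equation}

Given a Cantor measure with ratio $r$, let $\ell(j)=\lceil j/\log(1/r)\rceil$, so that $r2^{-j}<r^{\ell(j)}\le2^{-j}$. Note that $r<1/2$. The \emph{words of depth $j$} are the numbers $\sum_{i<\ell(j)}d_ir^i$ with $d_i\in\Lambda$. A word $y$ of depth $n$ determines its digits, so it has a truncation $y^{(j)}$ to each depth $j\le n$. There is a constant $C_0$ such that, for words $y,y'$ of depth $n\ge j$, we have $|y-y^{(j)}|\le C_02^{-j}$ and
\begin{equation}\label{eq:sep}
\begin{aligned}
y^{(j)}=y'^{(j)}&\ \Longrightarrow\ |y-y'|\le C_02^{-j},\\
y^{(j)}\ne y'^{(j)}&\ \Longrightarrow\ |y-y'|\ge C_0^{-1}2^{-j}.
\end{aligned}
\end{equation}

The following objects are fixed in Sections \ref{sec:incidence}, \ref{sec:slices} and \ref{sec:proof}, and implicit constants may depend on them.

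\medskip
\begin{center}
\begin{tabular}{ll}
\hline
$X$, $\alpha$, $\rho$ & A self-covering set, its upper box dimension and its ratio.\\
$\mu'$, $\beta'$, $r$ & A Cantor measure, its dimension and its ratio.\\
$\mu''$, $\beta''$ & A second Cantor measure and its dimension, or $\delta_0$ and $0$.\\
$\cY_j$, $\cV_j$ & The words of depth $j$ for $\mu'$ and $\mu''$ ($\cV_j=\{0\}$ if $\mu''=\delta_0$).\\
$c$ & The number $\alpha+\beta'-1$, assumed positive.\\
$K$ & A sufficiently large constant.\\
\hline
\end{tabular}
\end{center}

\section{Entropy and almost invariance}\label{sec:invariance}

Let $\chi_\sigma=\sigma^{-1}1_{[0,\sigma]}$. For a probability measure $\lambda$ on $\RR$ and $x\in\RR$, put
\[
\omega_\sigma(\lambda,x)=\|(\lambda-\lambda*\delta_x)*\chi_\sigma\|_1 .
\]
This quantity is convex in $\lambda$, even and subadditive in $x$, and at most $\min\{2,2|x|/\sigma\}$. More generally, moving the mass of $\lambda$ by distances at most $x$ changes $\lambda*\chi_\sigma$ by at most $2x/\sigma$ in $L^1$.

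Throughout, $\theta$ is uniform on $[0,1]$ and independent of the other random variables. It serves to translate the dyadic grid.

\begin{lem}\label{lem:bit}
Let $U$ be a real random variable and $\lambda$ its conditional law given a discrete variable $G$. For $j\ge1$ and $\sigma=2^{-j}$,
\[
H\bigl([U+\theta]_j\mid[U+\theta]_{j-1},\theta,G\bigr)\ge1-\EE\,\omega_\sigma(\lambda,\sigma).
\]
\end{lem}

\begin{proof}
Let $q_i=\lambda\{u:[u+\theta]_j=i\}$. The mean over $\theta$ of $\sum_i|q_i-q_{i+1}|$ is $\omega_\sigma(\lambda,\sigma)$. The entropy of $(p,1-p)$ is at least $1-|1-2p|$. Hence, for given $\theta$ and $G$, the conditional entropy is at least $1-\sum_i|q_{2i}-q_{2i+1}|$.
\end{proof}

The next lemma says that if both $U$ and $U+V$ are locally almost independent of $V$, then the law of $U$ is almost invariant under differences of values of $V$.

\begin{lem}\label{lem:translate}
Let $U,V$ be bounded real random variables, let $G,W$ take finitely many values, and let $D,m\ge0$ be integers. Suppose that $|V|\le\zeta2^{-D}$, and that $V$ is within $2^{-D-m}$ of a function of $(G,W)$. Suppose also that
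\[
I\bigl([U+\theta]_{D+m};W\mid\theta,G,[U+\theta]_D\bigr)\le\iota,
\]
and that the same holds with $U+V$ in place of $U$. Let $\cG$ be generated by $\theta$, $G$ and $[U+\theta]_D$. Let $\lambda$ be the law of $U$ given $\cG$, and let $V_1,V_2$ be conditionally independent copies of $V$ given $\cG$. Then for every $\sigma>0$,
\[
\EE\,\omega_\sigma(\lambda,V_1-V_2)=O\bigl(\sqrt\iota+\zeta+2^{-D-m}/\sigma\bigr).
\]
\end{lem}

\begin{proof}
For discrete variables $Z,W,\Gamma$ let
\[
d(Z,W\mid\Gamma)=\sum_{z,w,g}\bigl|\PP(z,w,g)-\PP(z,g)\PP(w\mid g)\bigr|.
\]
This is the mean $\ell^1$ distance between the laws of $Z$ given $(\Gamma,W)$ and given $\Gamma$. By Pinsker's inequality it is $O(\sqrt{I(Z;W\mid\Gamma)})$. By the triangle inequality it is a Lipschitz function of the joint law, in the $\ell^1$ norm, with an absolute constant.

For fixed $\theta$ put $Z=[U+\theta]_{D+m}$ and $\Gamma=(G,[U+\theta]_D)$, and define $Z',\Gamma'$ likewise from $U+V$. On average over $\theta$ we have $\PP(\Gamma\ne\Gamma')\le\zeta$. So both $d(Z,W\mid\Gamma)$ and $d(Z',W\mid\Gamma)$ have mean $O(\sqrt\iota+\zeta)$.

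Let $\lambda'$ be the law of $U+V$ given $\cG$. Let $\lambda_W,\lambda'_W$ be the laws of $U$ and $U+V$ given $\cG$ and $W$. Write $\lambda_1\approx\lambda_2$ if $\EE\|(\lambda_1-\lambda_2)*\chi_\sigma\|_1$ satisfies the bound in the statement. We have shown that $\lambda\approx\lambda_W$ and $\lambda'\approx\lambda'_W$. The assumption on $V$ gives $\lambda_W*\delta_V\approx\lambda'_W$. Thus $\lambda*\delta_V\approx\lambda'$. Since $\lambda$ and $\lambda'$ are $\cG$-measurable, this holds for $V_1$ and $V_2$ as well, and so $\lambda*\delta_{V_1}\approx\lambda*\delta_{V_2}$.
\end{proof}

\section{Local entropy for families of lines}\label{sec:incidence}

\subsection{Incidence systems}

We think of a pair $(t,z)$, with $0<t\le1$, as the line $x+ty=z$. A word $y\in\cY_j$ is \emph{incident} to it at depth $j$ if
\[
\dist(z-ty,X)\le K2^{-j}.
\]
We take $K\ge2C_0$, so that truncations of incident words are incident. Let $M_t(j,k)$ be the largest number of words in $\cY_{j+k}$ which have a common truncation to depth $j$ and are incident, at depth $j+k$, to a common line of slope $t$. Then
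\begin{equation}\label{eq:submult}
1\le M_t(j,k)=O(2^{\beta'k}),\qquad M_t(j,k+k')\le M_t(j,k)\,M_t(j+k,k').
\end{equation}

\begin{defn}
A sequence $(T_N)$ of Borel subsets of a fixed compact interval in $(0,1]$ is \emph{$\gamma$-light} if, for every $\eta>0$, there are arbitrarily large $k$ with
\[
\limsup_{N\to\infty}\ \sup_{t\in T_N}\frac1N\sum_{j<N}\Bigl(\frac{\log M_t(j,k)}k-\gamma\Bigr)^+\le\eta .
\]
A set is $\gamma$-light if the corresponding constant sequence is.
\end{defn}

Apply \eqref{eq:submult} to blocks of length $k$ and average over the $k$ possible positions of the blocks. This shows that, for a $\gamma$-light sequence,
\begin{equation}\label{eq:light}
\log M_t(j,j'-j)\le\gamma(j'-j)+o(N)
\end{equation}
uniformly in $t\in T_N$ and $0\le j\le j'\le N$.

\begin{defn}
An \emph{incidence system of exponent $\gamma>0$} consists of a $\gamma$-light sequence $(T_N)$, Borel functions $z_N:T_N\to\RR$, and Borel sets $\cI_N\subseteq T_N\times\cV_N\times\cY_N$ such that:
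\begin{enumerate}
\item if $(t,v,y)\in\cI_N$, then $y$ is incident to $(t,z_N(t)-tv)$ at depth $N$;
\item $\cI_N$ has mass at least $2^{\gamma N-o(N)}$ for the product of Lebesgue measure, the uniform probability on $\cV_N$, and counting measure on $\cY_N$.
\end{enumerate}
\end{defn}

We let $(t,v,y)$ be distributed according to the normalized restriction of this product measure to $\cI_N$, and write
\[
z=z_N(t)-tv,\qquad u_j=z-ty^{(j)},\qquad p_j=(y^{(j)},[u_j]_j).
\]
So $p_j$ is a point of $X\times\supp\mu'$ near the line $(t,z)$, seen at resolution $2^{-j}$. The digits of $u_j$ beyond the $j$-th give the position of the line relative to this point.

By \eqref{eq:light}, the fibers of $\cI_N$ over $(t,v)$ have size at most $2^{\gamma N+o(N)}$. Hence the law of $(t,v)$ has density at most $2^{o(N)}$. Given $(t,v)$, the word $y$ is uniform on its fiber. The probability that this fiber has fewer than $2^{(\gamma-\eta)N}$ elements is at most $2^{-\eta N+o(N)}$. Thus $H(y\mid t,z)\ge\gamma N-o(N)$. Together with \eqref{eq:light} and the chain rule this gives, uniformly in $j\le j'\le N$,
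\begin{equation}\label{eq:rate}
H(y^{(j')}\mid t,z,y^{(j)})=\gamma(j'-j)+o(N).
\end{equation}

In what follows, indices such as $aN$ are rounded down.

\begin{lem}\label{lem:regular}
After passing to a subsequence and replacing $\cI_N$ by subsets, we obtain an incidence system for which there is a Lipschitz function $\Phi$ on $[0,1]^2$ with
\[
\tfrac1N\,\info(p_{aN},[t]_{bN})\to\Phi(a,b)
\]
in probability and in mean, for all $a,b$. Moreover,
\begin{align}
\Phi(a+h,b)-\Phi(a,b)&\le(1+c)h,\label{eq:Phi1}\\
\Phi(a,b)&\le(1+c)a+b,\label{eq:Phi2}\\
\Phi(a,a)&\ge(1+\gamma+\beta'')a.\label{eq:Phi3}
\end{align}
\end{lem}

We call such a system \emph{regular}.

\begin{proof}
Let $Q=\lfloor N^{1/3}\rfloor$, and consider $\info(p_{aN},[t]_{bN})$ for $a,b\in\{0,1/Q,\ldots,1\}$. With high probability all of these are $O(N)$. So there is an event of probability $2^{-o(N)}$ on which all their integer parts are constant. Restrict $\cI_N$ to this event; we still have an incidence system. For each of these variables, the new information $\info'$ satisfies $\info'\ge\info-o(N)$ everywhere, and $\info'\le\info+u$ outside a set of new probability $2^{-u}$. So it is within $o(N)$ of a constant with high probability. By \eqref{eq:info}, this extends to all $(a,b)$, and the normalized constants are Lipschitz in $(a,b)$ up to $o(1)$. A subsequence of them converges. Convergence in mean follows since the variables take $2^{O(N)}$ values.

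By \eqref{eq:cover}, $p_{j+k}$ takes $O_\eta(2^{(\alpha+\beta'+\eta)k})$ values given $p_j$. This gives \eqref{eq:Phi1} and \eqref{eq:Phi2}. Finally let $A=aN$. The pair $(t,p_A)$ determines $v$ up to $O(2^{-A})$, and hence $v^{(A)}$ up to $O(1)$ choices. Therefore
\[
H(p_A,[t]_A)\ge H([t]_A)+H(v^{(A)}\mid t)+H(y^{(A)}\mid t,z)-O(1).
\]
The bound on the density of $(t,v)$ and \eqref{eq:rate} now give \eqref{eq:Phi3}.
\end{proof}

\subsection{Uncertainty in the slope spreads out the position}

The following proposition is the heart of the paper.

\begin{prop}\label{prop:key}
Consider a regular incidence system, and let $0<h<b<a\le1$ satisfy $\Phi(a,a)-\Phi(a,b)>h$. Write $A=aN$, $B=bN$ and $L=hN$. Then
\[
H\bigl([u_A]_{A+L}\mid p_A,[t]_B\bigr)\ge L-o(N).
\]
\end{prop}

\begin{proof}
Only $y^{(A)}$ plays a role, so in this proof we write $y$ for $y^{(A)}$. Put $U=u_A=z-ty$. For $D,j\ge0$ let $\cG_{D,j}$ be the $\sigma$-algebra generated by
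\[
\theta,\quad y,\quad[U+\theta]_D,\quad[t]_j,
\]
and let $\lambda_{D,j}$ be the law of $U$ given $\cG_{D,j}$. Unless stated otherwise, $A\le D<A+L$ and $B\le j\le A$, and averages are taken over these ranges.

Fix $\eta>0$. We choose constants, independent of $N$, in the following order. Let $2\delta=\Phi(a,a)-\Phi(a,b)-h$, let $w\ge8/\delta$ be an integer, and let $\eta_1=\eta\delta/4w$. Choose an integer $l$ with $2C_02^{-l}\le\eta$. An integer $k$ is chosen in Step 2. Finally $s$, and then $m$, are large integers chosen in Step 4.

\medskip
\textbf{Step 1: many digits of the slope are undetermined.}
Say that $(D,j)$ is \emph{fresh} if two conditionally independent copies $t_1,t_2$ of $t$, given $\cG_{D,j}$, satisfy
\[
\PP\bigl(|t_1-t_2|>2^{-j-w}\mid\cG_{D,j}\bigr)\ge1/w.
\]
This is an event in $\cG_{D,j}$. Let $J=(B+w\ZZ)\cap[B,A-w]$. We claim that with high probability, uniformly in $D$,
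\begin{equation}\label{eq:fresh}
|\{j\in J:(D,j)\text{ is fresh}\}|\ge\delta N/w.
\end{equation}

For fixed $\theta$, the pair $(y,[U+\theta]_D)$ determines $p_A$ up to $O(1)$ choices, and takes $O(2^L)$ values given $p_A$. By the chain rule, regularity and \eqref{eq:info}, with high probability
\[
\sum_{j\in J}\info([t]_{j+w}\mid\cG_{D,j})\ge\bigl(\Phi(a,a)-\Phi(a,b)-h\bigr)N-o(N)=2\delta N-o(N).
\]
Let $h_j$ be the conditional expectation of the $j$-th term given $\cG_{D,j}$. It is the entropy of the conditional law of $[t]_{j+w}$. The differences between the terms and the $h_j$ are martingale differences of variance $O_w(1)$. So $\sum_{j\in J}h_j\ge\frac32\delta N$ with high probability.

We always have $h_j\le w$. If $(D,j)$ is not fresh, then all but $1/w$ of the conditional mass of $[t]_{j+w}$ lies on three values, and so $h_j\le1+\log3+1<4$. Since $4|J|\le\delta N/2$, the claim follows.

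\medskip
\textbf{Step 2: a second point on the line.}
For $0\le\tau\le A$, let $y'=y'_\tau$ be a conditionally independent copy of $y$ given $(t,z,y^{(\tau)})$. Exchanging $y$ and $y'$ does not change the law of $(t,z,y,y')$. We claim that $k$ can be chosen so that, for large $N$,
\begin{equation}\label{eq:branch}
\sum_{\tau\le A-k}\PP\bigl(y'^{(\tau+k)}_\tau=y^{(\tau+k)}\bigr)\le\eta_1N.
\end{equation}

Let $q_\tau$ be the largest atom of the law of $y^{(\tau+k)}$ given $(t,z,y^{(\tau)})$. The $\tau$-th term of \eqref{eq:branch} is at most $\EE q_\tau$. The entropy of this law is at most
\[
1+(1-q_\tau)\log M_t(\tau,k)\le1+(1-q_\tau)\gamma k+\bigl(\log M_t(\tau,k)-\gamma k\bigr)^+.
\]
The sum over $\tau$ of the expected entropies telescopes, and by \eqref{eq:rate} it equals $k\gamma A+o(N)$. Hence
\[
\gamma\sum_\tau\EE q_\tau\le\frac Nk+\EE\sum_{\tau<N}\Bigl(\frac{\log M_t(\tau,k)}k-\gamma\Bigr)^++o(N).
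\]
Since $(T_N)$ is $\gamma$-light, a suitable large $k$ gives \eqref{eq:branch}.

From now on, to the pair $(D,j)$ we attach
\[
\tau=D+s-j\qquad\text{and}\qquad y'=y'_\tau.
\]
Because $h<b$, we have $0\le\tau\le A-k$ for large $N$. Say that $(D,j)$ is \emph{branching} if $\PP(y'^{(\tau+k)}\ne y^{(\tau+k)}\mid\cG_{D,j})\ge1/2$. By \eqref{eq:branch}, for each $D$,
\begin{equation}\label{eq:branch2}
\sum_j\PP\bigl((D,j)\text{ is not branching}\bigr)\le2\eta_1N.
\end{equation}

\medskip
\textbf{Step 3: approximate independence.}
Let $Z=([U+\theta]_{D+m},[t]_{j+m})$. We claim that the averages over $(D,j)$ of
\[
I_1=I\bigl([U+\theta]_{D+m};[t]_{j+m}\mid\cG_{D,j}\bigr)\qquad\text{and}\qquad I_2=I(y';Z\mid\cG_{D,j})
\]
tend to $0$.

For $I_1$, fix $D$ and sum over $j$ in a residue class modulo $m$. By the chain rule the sum is at most $H([U+\theta]_{D+m}\mid[U+\theta]_D)\le m$. So the average of $I_1$ is $O(m^2/N)$.

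For $I_2$, fix $\tau$, so that $y'$ is fixed and $j=D+s-\tau$. We have
\[
I_2=H(y'\mid\cG_{D,j})-H(y'\mid\cG_{D+m,j+m}).
\]
The sum over $D$ therefore telescopes, and is at most
\[
m\bigl(H(y'\mid\cG_{A,A-\tau})-H(y'\mid t,z,y)\bigr).
\]
The second entropy is $\gamma(A-\tau)+o(N)$ by \eqref{eq:rate}. To bound the first, fix the values of the variables generating $\cG_{A,A-\tau}$, and one line $(t_0,z_0)$ compatible with them, with $t_0\in T_N$. For any other compatible line $(t,z)$ and any possible $y'$,
\[
(z-ty')-(z_0-t_0y')=\bigl((z-ty)-(z_0-t_0y)\bigr)+(t-t_0)(y-y')=O(2^{-A}).
\]
So $y'$ is incident to one of $O(1)$ fixed lines of slope $t_0$, and it takes $O(M_{t_0}(\tau,A-\tau))$ values. By \eqref{eq:light}, the first entropy is at most $\gamma(A-\tau)+o(N)$. Thus the sum over $D$ is $o(N)$, uniformly in $\tau$. Summing over $\tau$ proves the claim.

\medskip
\textbf{Step 4: almost invariance.}
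Let $G=(y,y',[t]_j)$ and $W=[t]_{j+m}$. By the chain rule,
\begin{equation}\label{eq:I3}
I\bigl([U+\theta]_{D+m};W\mid\theta,G,[U+\theta]_D\bigr)\le I_1+I_2 .
\end{equation}
By the symmetry between $y$ and $y'$, the same bound holds for $U'=z-ty'$. Now
\[
U'=U+V+2^{-j}[t]_j(y-y'),\qquad\text{where }V=(t-2^{-j}[t]_j)(y-y').
\]
The last term of $U'$ is a function of $G$. It can be absorbed into $\theta$ modulo $1$ without changing the mutual information. Hence \eqref{eq:I3} also holds for $U+V$. By \eqref{eq:sep}, $|V|\le C_02^{-D-s}$, and $(G,W)$ determines $V$ up to $C_02^{-D-s-m}\le2^{-D-m}$.

Apply Lemma \ref{lem:translate} with
\[
\sigma=2^{-D-s+l}.
\]
It bounds the mean of $\omega_\sigma(\lambda,(t_1-t_2)(y-y'))$, where $\lambda$ and the law of the independent copies $t_1,t_2$ are conditioned on $\cG_{D,j}$ and $y'$. Up to an error $O(2^{-D-m}/\sigma)$, this mean depends on these conditional laws only through the conditional law of $Z$. By Pinsker's inequality, omitting $y'$ from the conditioning changes the law of $Z$ by $O(\sqrt{I_2})$ in mean. We conclude that
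\begin{equation}\label{eq:inv}
\EE\,\omega_\sigma(\lambda_{D,j},\Delta)=O\bigl(\sqrt{I_1+I_2}+2^{-s}+2^{s-m}\bigr),\qquad\Delta=(t_1-t_2)(y-y'),
\end{equation}
where now $t_1$, $t_2$ and $y'$ are conditionally independent given $\cG_{D,j}$.

We always have $|\Delta|\le C_02^{-l}\sigma\le\eta\sigma/2$. Put $R=C_02^{w+k+l}$. If $(D,j)$ is fresh and branching, then by \eqref{eq:sep} we have $|\Delta|\ge\sigma/R$ with conditional probability at least $1/2w$. When this happens, $\sigma$ is a sum of at most $R$ copies of $|\Delta|$ and a remainder smaller than $|\Delta|$, so
\[
\omega_\sigma(\lambda_{D,j},\sigma)\le R\,\omega_\sigma(\lambda_{D,j},\Delta)+\eta.
\]
Say that $(D,j)$ is \emph{rough} if $\omega_\sigma(\lambda_{D,j},\sigma)>2\eta$. It follows that
\[
\PP\bigl((D,j)\text{ is fresh, branching and rough}\bigr)\le\frac{2wR}\eta\,\EE\,\omega_\sigma(\lambda_{D,j},\Delta).
\]
The factor $2wR/\eta$ does not depend on $s$ or $m$. By \eqref{eq:inv} and Step 3 we may choose $s>l$, and then $m$, so that the average of the right-hand side is at most $\eta_1$ for large $N$. Together with \eqref{eq:branch2}, this gives
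\begin{equation}\label{eq:rough}
\frac1L\sum_D\sum_j\PP\bigl((D,j)\text{ is fresh and rough}\bigr)\le4\eta_1N.
\end{equation}

\medskip
\textbf{Step 5: averaging over scales.}
By \eqref{eq:fresh}, \eqref{eq:rough} and Markov's inequality, the probability that $(D,j)$ is rough for every $j\in J$ is at most $\eta+o(1)$, on average over $D$. Fix $D$, and note that $\sigma$ does not depend on $j$. Let $j^*$ be the first $j\in J$ for which $(D,j)$ is not rough, or $\max J$ if there is none. This is a stopping time, so $\lambda_{D,B}=\EE(\lambda_{D,j^*}\mid\cG_{D,B})$.

Let $\lambda$ be the law of $U$ given $(y,[t]_B)$, and put $e=s-l$. By convexity,
\[
\frac1L\sum_D\EE\,\omega_{2^{-D-e}}(\lambda,2^{-D-e})\le\frac1L\sum_D\EE\,\omega_{2^{-D-e}}(\lambda_{D,j^*},2^{-D-e})\le4\eta+o(1).
\]
Apply Lemma \ref{lem:bit} at each level $D+e$ and sum over $D$. Shifting the levels back by $e$ and removing $\theta$ costs $O(e)$. We obtain
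\[
H\bigl([U]_{A+L}\mid[U]_A,y,[t]_B\bigr)\ge(1-4\eta)L-o(N).
\]
Since $\eta$ was arbitrary, the proof is complete.
\end{proof}

\begin{cor}\label{cor:growth}
In the setting of Proposition \ref{prop:key}, if $a+h\le1$ then
\[
\Phi(a+h,b)-\Phi(a,b)\ge(1+\gamma)h.
\]
\end{cor}

\begin{proof}
We have $u_A=u_{A+L}+t(y^{(A+L)}-y^{(A)})$ and $B\ge L$. So $(p_{A+L},[t]_B)$ determines $[u_A]_{A+L}$, and hence $p_A$, up to $O(1)$ choices. Therefore $H(p_{A+L},[t]_B)-H(p_A,[t]_B)$ is at least
\[
H\bigl([u_A]_{A+L}\mid p_A,[t]_B\bigr)+H\bigl(y^{(A+L)}\mid t,z,y^{(A)}\bigr)-O(1).
\]
Now use the proposition and \eqref{eq:rate}.
\end{proof}

\section{Slices and slopes}\label{sec:slices}

\subsection{Most slopes are light}

\begin{prop}\label{prop:light}
There are compact $c$-light sets $T\subseteq(0,1]$ of measure arbitrarily close to $1$. If $X=[0,1]$, then $[1/2,1]$ is $c$-light.
\end{prop}

\begin{proof}
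If $X=[0,1]$ then $c=\beta'$, and \eqref{eq:submult} suffices. In general, let $\pi:(0,1]\to(\rho,1]$ be reduction modulo powers of $\rho$. The map $Rt=\pi(rt)$ is a rotation of $(\rho,1]$ in logarithmic coordinates. For $t$ bounded away from $0$ we claim that
\begin{equation}\label{eq:renorm}
M_t(j,k)=O\bigl(M_{t'}(0,k)\bigr),\qquad\text{where }t'=R^{\ell(j)}\pi(t).
\end{equation}
Indeed, write $tr^{\ell(j)}=\rho^bt'$ with $b\ge0$. The words counted by $M_t(j,k)$ have the form $y^{(j)}+r^{\ell(j)}y_1$, where $y_1$ has $\ell(k)$ or $\ell(k)-1$ digits. The corresponding points $z-ty$ lie in an interval of length $O(\rho^b)$, and within $O(\rho^b2^{-k})$ of $X$. Cover the relevant part of $X$ by $O(1)$ translates of $\rho^bX$ and rescale by $\rho^{-b}$. Each $y_1$, with a digit appended if necessary, is then incident at depth $k$ to one of $O(1)$ lines of slope $t'$. This proves \eqref{eq:renorm}.

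Let $j_n=\lfloor n\log(1/r)\rfloor$, so that $\ell(j_n)=n$. By \eqref{eq:submult} and \eqref{eq:renorm}, the functions $\log M_t(0,j_n)+C$ form a subadditive cocycle over $R$ when $C$ is large. By Kingman's theorem there is an $R$-invariant function $\gamma(t)$ on $(\rho,1]$ such that
\[
g_k(t)=\Bigl|\frac{\log M_t(0,k)}k-\gamma(t)\Bigr|\to0
\]
almost everywhere and in $L^1$. The Birkhoff averages of $g_k$ converge almost everywhere to a function $g_k^*$ with the same integral, and $g^*_{k_i}\to0$ almost everywhere along some sequence $k_i$. By Egorov's theorem, there are compact sets $T\subseteq(0,1]$ of measure close to $1$ such that all of these countably many limits are uniform on $\pi(T)$. By \eqref{eq:renorm},
\begin{equation}\label{eq:uniform}
\lim_{i\to\infty}\limsup_{N\to\infty}\ \sup_{t\in T}\frac1N\sum_{j<N}\Bigl(\frac{\log M_t(j,k_i)}{k_i}-\gamma(\pi t)\Bigr)^+=0 .
\end{equation}

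It remains to show that $\gamma(t)\le c$ almost everywhere. Suppose not. Then for some $T$ as above there are a number $\gamma>c$ and, along a subsequence, sets $T_N\subseteq T\cap(\rho,1]$ of measure $\Omega(1/N)$ on which $\gamma(t)=\gamma+o(1)$. By \eqref{eq:uniform} they form a $\gamma$-light sequence. For $t\in T_N$ choose measurably a line $(t,z_N(t))$ incident to $M_t(0,N)=2^{\gamma N+o(N)}$ words. These incidences form a system of exponent $\gamma$ with $\mu''=\delta_0$, which we may assume regular.

Take $a=1/2$, $b=(\gamma-c)/8$ and $h=b/2$. By \eqref{eq:Phi2} and \eqref{eq:Phi3},
\[
\Phi(a,a)-\Phi(a,b)\ge(\gamma-c)/2-b>h.
\]
Corollary \ref{cor:growth} now contradicts \eqref{eq:Phi1}.
\end{proof}

\subsection{A point does not determine the first digits of the slope}

Proposition \ref{prop:key} needs undetermined digits somewhere in the expansion of $t$. For the Fourier estimate we need them near its beginning.

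\begin{prop}\label{prop:slope}
In a regular incidence system of exponent $c$, for every $0<b<1$,
\[
\Phi(1,b)-\Phi(1,0)\ge\beta''b.
\]
\end{prop}

\begin{proof}
Let $\Psi(a)=\Phi(a,b)-\Phi(a,0)$. By \eqref{eq:Phi2} and \eqref{eq:Phi3} we have $\Phi(a,a)-\Phi(a,0)\ge\beta''a$. In particular $\Psi(b)\ge\beta''b$. Suppose that $\Psi(1)<x<\beta''b$, and let $a\in(b,1)$ be the last point at which $\Psi(a)=x$. Then
\[
\Phi(a,a)-\Phi(a,b)\ge\beta''a-\Psi(a)>0 .
\]
For all small $h>0$, Corollary \ref{cor:growth} gives $\Phi(a+h,b)-\Phi(a,b)\ge(1+c)h$, while \eqref{eq:Phi1} gives $\Phi(a+h,0)-\Phi(a,0)\le(1+c)h$. Thus $\Psi(a+h)\ge x$, contrary to the choice of $a$.
\end{proof}

\section{Large Fourier coefficients}\label{sec:fourier}

A \emph{$2^{-m}$-measure} is a probability measure on $2^{-m}\ZZ\cap[0,1)$, and $\|\cdot\|_2$ denotes the $\ell^2$ norm of its atoms. Suppose that $D$ divides $m$. A subset of $2^{-m}\ZZ\cap[0,1)$ is \emph{uniform with branching numbers} $(R_s)_{0\le s<m/D}$ if each dyadic interval of length $2^{-sD}$ meeting it contains exactly $R_s$ dyadic intervals of length $2^{-(s+1)D}$ meeting it. We use the following part of \cite[Theorem 2.1]{Sh19}.

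\begin{thm}[Shmerkin]\label{thm:inverse}
Given $\e>0$ and $D_0$, there are $D\ge D_0$ and $\e'>0$ such that the following holds for all large multiples $m$ of $D$. Let $\lambda_1,\lambda_2$ be $2^{-m}$-measures with $\|\lambda_1*\lambda_2\|_2\ge2^{-\e'm}\|\lambda_1\|_2$. After translating the measures, there are uniform sets $A_i\subseteq\supp\lambda_i$, with branching numbers $R_{i,s}$, such that:
\begin{enumerate}
\item $\|\lambda_1|_{A_1}\|_2\ge2^{-\e m}\|\lambda_1\|_2$, and the atoms of $\lambda_1|_{A_1}$ agree up to a factor $2$;
\item $\lambda_2(A_2)\ge2^{-\e m}$;
\item for each $s$, either $R_{2,s}=1$ or $R_{1,s}\ge2^{(1-\e)D}$.
\end{enumerate}
\end{thm}

The next lemma is a flattening argument of a familiar kind.

\begin{lem}\label{lem:spectrum}
Let $X$ satisfy \eqref{eq:cover} with $0<\alpha\le1$, and let $K'\ge1$. For every $\eta>0$ there is a $\delta>0$ such that the following holds for large $L$. Let $\lambda$ be a measure supported on the intersection of $[-K',K']$ with an affine image of $X$. Suppose that $\lambda(J)\le2^{\delta L}|J|^\alpha$ for all intervals with $2^{-4L}\le|J|\le1$. Then
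\[
\bigl|\{\xi:|\xi|\le2^{2L+1},\ |\widehat\lambda(\xi)|\ge2^{-\delta L}\}\bigr|\le2^{\eta L}.
\]
\end{lem}

\begin{proof}
Assume $\eta<1$ and let $\e=\alpha\eta/100$. Take $D_0$ large in terms of $\e$, let $D,\e'$ be given by Theorem \ref{thm:inverse}, and put $k=\lceil1/\e'\rceil+1$. Let $m$ be the least multiple of $D$ exceeding $3L$, and let $\delta\le\e$ be small.

The mass of $\lambda$ is $O(2^{\delta L})$, and we may assume that it is at least $2^{-\delta L}$. Normalize $\lambda$, map it into $[0,1/k)$ by $x\mapsto(x+K')/3kK'$, and round down to $2^{-m}\ZZ$. This gives a $2^{-m}$-measure $\lambda_2$ whose atoms are $O(2^{2\delta L-\alpha m})$.

Suppose that $\|\lambda_1*\lambda_2\|_2\ge2^{-\e'm}\|\lambda_1\|_2$, and take $A_1,A_2$ as in the theorem. Then $|A_2|\ge2^{(\alpha-2\e)m}$. By \eqref{eq:cover} and the choice of $D_0$, also $R_{2,s}\le2^{(\alpha+\e)D}$ for all $s$. So $R_{2,s}>1$ for a proportion at least $1-3\e/\alpha$ of the indices $s$. Hence $|A_1|\ge2^{(1-4\e/\alpha)m}$, and
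\[
\|\lambda_1\|_2^2\le2^{2\e m}\cdot2/|A_1|\le2^{-(1-\eta/6)m}.
\]
Apply this to the successive convolution powers of $\lambda_2$. Their norms do not increase, and cannot drop by a factor $2^{-\e'm}$ at each of $k-1$ steps. So $\|\lambda_2^{*k}\|_2^2\le2^{-(1-\eta/6)m}$, and by Parseval's identity
\[
\int_{|\xi|\le2^{m-1}}|\widehat{\lambda_2}(\xi)|^{2k}\,d\xi\le2^{\eta m/6}.
\]
If $\xi$ lies in the set in the statement, then $|\widehat{\lambda_2}(3kK'\xi)|\ge2^{-3\delta L}$, because the rounding error is $O(2^{-L})$. That set therefore has measure at most $2^{\eta m/6+6k\delta L}$. This is at most $2^{\eta L}$ if $\delta$ is small enough.
\end{proof}

The conclusion clearly remains true for all smaller $\delta$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{From oscillation to incidences}

Choose an integer $q\ge2$ with $\alpha+\beta(1-1/q)>1$. Separate the digits of $\mu$ whose index is divisible by $q$ from the others. This gives $\mu=\mu'*\mu''$, where $\mu'$ and $\mu''$ are Cantor measures with a common ratio $r$ and dimensions $\beta'=\beta(1-1/q)$ and $\beta''=\beta/q$. In particular $c>0$ and $\beta''>0$. We take $K$ so large that $\supp\mu\subseteq[1-K,K-1]$. Let $T$ be a $c$-light set given by Proposition \ref{prop:light}.

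Suppose that the conclusion fails for $T$. Then along a sequence $n\to\infty$ there are measures $\nu$ satisfying \eqref{eq:frostman} with $\e=o(1)$, sets $E\subseteq T$ with $|E|\ge2^{-o(n)}$, and Borel functions $z(t)$ with
\begin{equation}\label{eq:bad}
|\nu*\mu_t*\psi_n(z(t))|\ge2^{-o(n)}\qquad(t\in E).
\end{equation}
Put $h=\beta''/4$ and write $n=N+L$ with $L=hN+O(1)$. Let $\ell=\ell(N)$, and define
\[
g_t=2^{(\alpha-1)N}\,\nu*\mu_{tr^\ell}*\psi_n .
\]
This function is supported within $K2^{-N}$ of $X$. Conditioning on the first $\ell$ digits of $\mu'$ and $\mu''$ gives
\begin{equation}\label{eq:expand}
\nu*\mu_t*\psi_n(z)=\frac{2^{(1-\alpha)N}}{|\cY_N|}\cdot\frac1{|\cV_N|}\sum_{v\in\cV_N}\sum_{y\in\cY_N}g_t(z-tv-ty),
\end{equation}
and the first factor is comparable to $2^{-cN}$.

We claim that if $\dist(t,T)\le2^{-L}$ and $J$ is an interval of length $2^{-n}$, then
\begin{equation}\label{eq:sup}
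(\nu*\mu'_{tr^\ell})(J)\le2^{-\alpha N-L+o(N)}.
\end{equation}
It is enough to treat $t\in T$, since changing $t$ by $2^{-L}$ moves mass by $O(2^{-n})$. Split $\mu'_{tr^\ell}$ into cylinders of diameter $O(2^{-n})$ and mass $O(2^{-\beta'L})$. Each contributes at most $2^{-\beta'L-\alpha n+o(N)}$. The number which contribute at all is $O(M_t(N,L))\le2^{cL+o(N)}$. This proves \eqref{eq:sup}. The bound persists after convolution with $\mu''_{tr^\ell}$, so for such $t$
\begin{equation}\label{eq:lip}
|g_t|\le2^{o(N)},\qquad|\partial_xg_t|\le2^{n+o(N)},\qquad|\partial_tg_t|\le2^{L+o(N)}.
\end{equation}

For each $t\in T$ and $v$, at most $2^{cN+o(N)}$ terms of the inner sum in \eqref{eq:expand} are non-zero. So if $\e_N\to0$ slowly enough, the terms of modulus below $2^{-\e_NN}$ account for less than half of the lower bound in \eqref{eq:bad}. By \eqref{eq:lip}, the set
\[
\cI_N=\bigl\{(t,v,y)\in E\times\cV_N\times\cY_N:|g_t(z(t)-tv-ty)|\ge2^{-\e_NN}\bigr\}
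\]
then has mass at least $2^{cN-o(N)}$. It is an incidence system of exponent $c$, and we pass to a regular one. By construction,
\begin{equation}\label{eq:large}
|g_t(u_N)|\ge2^{-\e_NN}\qquad\text{almost surely.}
\end{equation}

By \eqref{eq:Phi2} and \eqref{eq:Phi3}, $\Phi(1,1)-\Phi(1,2h)\ge\beta''-2h>h$. Proposition \ref{prop:key}, with $a=1$ and $b=2h$, gives
\begin{equation}\label{eq:flat}
H\bigl([u_N]_n\mid p_N,[t]_L\bigr)\ge L-o(N).
\end{equation}
Proposition \ref{prop:slope}, with $b=h$, gives
\begin{equation}\label{eq:top}
\info([t]_L\mid p_N)\ge\beta''L-o(N)\qquad\text{with high probability.}
\end{equation}
We shall see that \eqref{eq:large}, \eqref{eq:flat} and \eqref{eq:top} are incompatible.

\subsection{At each location few slopes oscillate}

\begin{lem}\label{lem:L2}
For every $\eta\in(0,1)$ there is a $\delta>0$ such that the following holds for large $N$. Let $I$ be a dyadic interval of length $2^{-N}$. Then all but at most $2^{\eta L}$ of the dyadic intervals $\Theta$ of length $2^{-L}$ which meet $T$ satisfy
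\[
2^{N+L}\int_\Theta\int_I|g_t(x)|^2\,dx\,dt\le2^{-\delta L}.
\]
\end{lem}

\begin{proof}
Let $x_I$ be the left endpoint of $I$. Restrict $2^{\alpha N}\nu$ to the $K2^{-N}$-neighborhood of $I$, and let $\lambda$ be its image under $x\mapsto2^N(x-x_I)$. Then $\lambda(J)\le2^{o(N)}|J|^\alpha$ for $2^{-4L}\le|J|\le1$, and $\lambda$ has mass at most $2^{o(N)}$. Put $\kappa=2^Nr^\ell\in(r,1]$. For $x\in I$ we have $g_t(x)=\lambda*\mu_{\kappa t}*\psi_L(2^N(x-x_I))$, so
\begin{equation}\label{eq:plancherel}
2^N\int_I|g_t|^2\le\int|\widehat\lambda(\xi)|^2\,|\widehat{\mu'}(\kappa t\xi)|^2\,|\widehat{\mu''}(\kappa t\xi)|^2\,|\widehat{\psi_0}(2^{-L}\xi)|^2\,d\xi .
\end{equation}
Let $\dist(t,T)\le2^{-L}$. By \eqref{eq:sup}, the measure $\lambda*\mu'_{\kappa t}$ gives mass at most $2^{-L+o(N)}$ to intervals of length $2^{-L}$. Hence
\begin{equation}\label{eq:L2main}
\|\lambda*\mu'_{\kappa t}*\psi_L\|_{L^2}+\|\lambda*\mu'_{\kappa t}*\varphi_L\|_{L^2}\le2^{o(N)}.
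\end{equation}

Apply Lemma \ref{lem:spectrum} first to $\lambda$, and then to $\mu''$ and its support. We obtain $\delta_1<\eta/4$, and then $\delta<\delta_1/2$, both independent of $I$, such that the sets
\[
S=\{|\xi|\le2^{2L}:|\widehat\lambda(\xi)|\ge2^{-\delta_1L}\},\qquad Q=\{|\xi|\le2^{2L+1}:|\widehat{\mu''}(\xi)|\ge2^{-\delta L}\}
\]
satisfy $|S|\le2^{\eta L/4}$ and $|Q|\le2^{\delta_1L}$.

In \eqref{eq:plancherel}, the range $|\xi|>2^{2L}$ contributes at most $2^{-L}$, by the rapid decay of $\widehat{\psi_0}$. The range $|\xi|<2^{(1-\delta)L}$ contributes at most $2^{-2\delta L+o(N)}$, by \eqref{eq:L2main} and $\widehat{\psi_0}(0)=0$. Among the remaining frequencies, those with $\kappa t\xi\notin Q$ contribute at most $2^{-2\delta L+o(N)}$, again by \eqref{eq:L2main}. Those with $\kappa t\xi\in Q$ and $\xi\notin S$ contribute $O(2^{-2\delta_1L}|Q|)=O(2^{-\delta_1L})$. What is left is at most
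\[
G(t)=2^{o(N)}\bigl|\{\xi\in S:|\xi|\ge2^{(1-\delta)L},\ \kappa t\xi\in Q\}\bigr|.
\]
By Fubini's theorem, $\int G(t)\,dt\le2^{o(N)}|S||Q|2^{-(1-\delta)L}$. So the number of $\Theta$ with $2^L\int_\Theta G>2^{-2\delta L}$ is at most $2^{(\eta/4+\delta_1+3\delta)L+o(N)}\le2^{\eta L}$. All other $\Theta$ meeting $T$ satisfy the conclusion.
\end{proof}

\subsection{Conclusion}

Apply Lemma \ref{lem:L2} with $\eta=\beta''/2$. Let $I$ and $\Theta$ be the dyadic intervals of lengths $2^{-N}$ and $2^{-L}$ containing $u_N$ and $t$. The interval $I$ is determined by $p_N$, and at most $2^{\beta''L/2}$ intervals $\Theta$ are exceptional for it. By \eqref{eq:top}, the probability that $\Theta$ is exceptional for $I$ tends to $0$.

Suppose that it is not exceptional. Consider the dyadic intervals $J\subseteq I$ of length $2^{-n}$ for which $|g_t(x)|\ge2^{-\e_NN}$ somewhere on $\Theta\times J$. By \eqref{eq:lip}, the integral of $|g_t(x)|^2$ over each such $\Theta\times J$ is at least $2^{-L-n-o(N)}$. By Lemma \ref{lem:L2} there are therefore at most $2^{(1-\delta)L+o(N)}$ of them. By \eqref{eq:large}, $u_N$ lies in one of them. It follows that
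\[
H\bigl([u_N]_n\mid p_N,[t]_L\bigr)\le(1-\delta)L+o(N).
\]
This contradicts \eqref{eq:flat}, and Theorem \ref{thm:main} is proved. \qed

\section{Sumsets and the Kakeya problem}\label{sec:applications}

\subsection{Proofs of Theorems \ref{thm:invariant} and \ref{thm:borel}}

Write $F_{n,t}=\nu*\mu_t*\psi_n$, so that $\nu*\mu_t=\nu*\mu_t*\varphi_0+\sum_{n\ge0}F_{n,t}$ as distributions. Suppose that $\|F_{n,t}\|_\infty=O(2^{-\e n})$. Since also $\|F'_{n,t}\|_\infty=O(4^n)$, the measure $\nu*\mu_t$ has a H\"older continuous density. If $\nu\ne0$, this density is positive on an interval, and that interval lies in $\supp\nu+t\supp\mu$.

Every self-similar set contains supports of Cantor measures whose dimensions are arbitrarily close to its own \cite[Proposition 6]{PS}. So in both theorems we may assume that $Y=\supp\mu$ for a Cantor measure $\mu$. Replacing $Y$ by $-Y$, it is enough to consider $t>0$.

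\begin{proof}[Proof of Theorem \ref{thm:invariant}]
If $X$ is self-similar, replace it too by the support of a Cantor measure. In either case $X$ is self-covering and $\dim X$ equals its box dimension $\alpha$; for invariant sets the equality is due to Furstenberg \cite{Fu67}. Take $T$ and $\e$ from Theorem \ref{thm:main}. Frostman's lemma gives a measure $\nu\ne0$ on $X$ satisfying \eqref{eq:frostman}. By the Borel--Cantelli lemma, $X+tY$ contains an interval for almost every $t\in T$, and hence for almost every $t\in(0,1]$. Larger $t$ are covered because $Y$ contains arbitrarily small homothetic copies of itself.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:borel}]
Apply Theorem \ref{thm:main} with $X=[0,1]$ and $T=[1/2,1]$; we may assume $\e<1$. If $\nu$ satisfies \eqref{eq:frostman}, then $\|\partial_tF_{n,t}\|_\infty=O(2^{(1+\e)n})$. So if $\|F_{n,t}\|_\infty>2^{1-\e n}$, the norm exceeds $2^{-\e n}$ on an interval around $t$ of length comparable to $2^{-(1+2\e)n}$. The set of such $t\in T$ is therefore covered by $O(2^{(1+\e)n})$ intervals of that length. Hence $\|F_{n,t}\|_\infty=O(2^{-\e n})$ for all $t\in T$ outside a set of dimension at most
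\[
\frac{1+\e}{1+2\e}\le1-\frac\e3 .
\]
If $\dim A>1-\e/3$, then by Frostman's lemma a translate of $A$ has a compact subset in $[0,1]$ carrying such a measure $\nu\ne0$. This proves the theorem, with $\e/3$ in place of $\e$, for $t\in[1/2,1]$. Applying it to the sets $2^kA$, $k\in\ZZ$, gives all $t>0$.
\end{proof}

\subsection{Proofs of Corollary \ref{cor:kakeya} and Theorem \ref{thm:maximal}}

\begin{proof}[Proof of Corollary \ref{cor:kakeya}]
We may assume that $E$ is Borel. The set $A=\RR\setminus(E+\mathbb Q)$ has full measure. If $z+tY\subseteq E$, then $A-tY$ is disjoint from $z+\mathbb Q$, and so has empty interior. Now apply Theorem \ref{thm:borel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:maximal}]
Replacing $\mu$ by its reflection, we must bound the integral of $\sup_z|f|*\mu_t(z)$. Let $\e$ be given by Theorem \ref{thm:main} for $X=[0,1]$, and let $1/\e<p<\infty$. By the Vitali--Carath\'eodory theorem we may assume that $f\ge0$ is lower semicontinuous, and that $\|f\|_p\le1$. Let $\tilde f(x)=\sup_{k\in\ZZ}f(x+k)$ and $d\nu=\tilde f\,1_{[0,1]}\,dx$. Since $\int_0^1\tilde f^p\le1$, H\"older's inequality gives $\nu(I)\le|I|^{1-1/p}$. Thus \eqref{eq:frostman} holds, and $\|F_{n,t}\|_\infty=O(2^{n/p})$ for every $t$.

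The function $\tilde f$ is periodic and lower semicontinuous. By Fatou's lemma,
\[
f*\mu_t(z)\le\liminf_{n\to\infty}\tilde f*\mu_t*\varphi_n(z)=O\Bigl(1+\sum_n\|F_{n,t}\|_\infty\Bigr),
\]
uniformly in $z$. By Theorem \ref{thm:main}, for $n\ge n_0$,
\[
\int_{1/2}^1\|F_{n,t}\|_\infty\,dt\le2^{-\e n}+O(2^{(1/p-\e)n}),
\]
and this is summable. For $p=\infty$, apply the case of finite $p$ to the restriction of $f$ to the null set $\{|f|>\|f\|_\infty\}$.
\end{proof}

\subsection{Limitations and open questions}\label{sub:limits}

The threshold in Theorem \ref{thm:invariant} cannot be lowered, since $\dim(X+tY)\le\dim X+\dim Y$ for these sets. Exceptional $t$ do occur. If $X=Y$ consists of the numbers with digits $0,1,2$ in base $7$, then $2\dim X>1$, but $X+Y$ is null.

The self-similarity of $Y$ cannot be replaced by a bound on its dimension. Let $(q_j)$ list each rational number infinitely often, let $\|\cdot\|$ denote distance to the nearest integer, and put
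\begin{align*}
A&=\{x\in[1,2]:\|\lambda_j\log(q_j-x)\|\le1/j\text{ whenever }q_j-x\ge1/j\},\\
B&=\{y\in[1,2]:\|\lambda_j\log y\|\le1/j\text{ for all }j\}.
\end{align*}
If $\lambda_j$ grows fast enough, both sets have dimension $1$ by the mass distribution principle. If $t>0$ and a rational $q$ lies in $A+tB$, then $\|\lambda_j\log t\|\le2/j$ for all large $j$ with $q_j=q$. This confines $t$ to a null set. So $A+tB$ has empty interior for almost every $t>0$.

Two questions remain. Does Theorem \ref{thm:invariant} hold when $Y$ is also an arbitrary invariant set? Our proof needs the exact convolution factor $\mu''$, which such a set need not provide. And does $A+tY$ contain an interval for almost every $t$, for every Borel set $A$ with $\dim A+\dim Y>1$? Theorem \ref{thm:main} reaches this threshold only for sets of almost full dimension inside a self-covering set.

\end{document}
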